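\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bt}{{\bf t}}
\newcommand{\bi}{{\bf i}}
\newcommand{\Hnull}{{\stackrel{\circ}H}{}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\def\p{\partial}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}
\title{Maxwell's Equations without Scalar Impedance:\\
Rigidity of Non-Birefringent Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} We study the inverse boundary value problem of electrodynamics when the permittivity and the permeability are smooth, anisotropic and independent of each other. We prove that if such a medium has the same admittance map on a boundary patch as a medium with scalar wave impedance, then the two media differ by a change of coordinates. For two arbitrary media, the data determine the region of scalar impedance adjacent to the patch, and the material parameters in that region. There is no condition on the rays, and no assumption of smallness, genericity or analyticity. The results hold in every bounded smooth domain of $\R^3$ with connected boundary. The proof combines the boundary control method for an elliptic extension of Maxwell's system, the recently announced solution of the anisotropic Calder\'on problem, and an estimate for holomorphic functions with positive real part.

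\section*{Introduction}

A linear lossless electromagnetic medium is described by two positive tensors, the permittivity $\epsilon$ and the permeability $\mu$. Where they are proportional, the medium has scalar wave impedance and both polarizations travel with one speed. Elsewhere the medium is birefringent. A change of coordinates makes an isotropic medium anisotropic without affecting boundary measurements, but it creates no birefringence. It is therefore natural to ask whether a birefringent medium can imitate an isotropic one. The question has practical content, because the absence of birefringence inside a body cannot be checked in advance.

The basic uniqueness theorems do not answer it, since they restrict both of the media that are compared. Isotropic media were distinguished from each other at a fixed frequency in \cite{OPS}, \cite{OS}. The result of \cite{KSU} concerns tensors which are both conformal to a metric with a special product structure. In the time domain, the boundary control method \cite{Be}, \cite{BK}, \cite{KKL} was applied to electrodynamics in \cite{BIPS}. Kurylev, Lassas and Somersalo \cite{KLS} then proved global uniqueness, up to a diffeomorphism, within the class of media with scalar impedance. For birefringent scatterers in a homogeneous background, the support is determined under definiteness conditions on the contrast \cite{CC}. A related rigidity theorem for homogeneous elastic bodies among isotropic ones is in \cite{ISY}.

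Very recently, a solution of the smooth anisotropic Calder\'on problem was given in the preprint \cite{OA}. Applied to the static limit of the data, it determines $\epsilon$ up to a diffeomorphism. It does not say how $\mu$ is placed relative to $\epsilon$. In particular, it does not exclude the birefringent medium obtained from an isotropic one by deforming $\mu$ and leaving $\epsilon$ unchanged.

The obstacle to the boundary control method is well known. With two wave speeds, the controlled waves are confined by the faster speed, while unique continuation can be expected only at the slower one; see \cite{BL}, \cite{Yi}. Thus the controlled subspaces of a birefringent medium have no usable description.

We start from two ideas of \cite{KLS}. Maxwell's system is completed by longitudinal fields to a system that has a single speed when the impedance is scalar, and the controlled subspaces are then identified by duality. We apply the second idea to one medium only. In the other we use nothing but the finite speed of propagation. This gives an isometry between the two spaces of fields that can move supports away from the known region only slightly. The new point is that this one-sided information suffices. It makes the matrix elements of the isometry into holomorphic functions with positive real part. From these we deduce that a small discrepancy between the permeabilities is bounded by a higher power of itself.

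The link between causality and analyticity is classical \cite{FS}. A superlinear improvement by interpolation is also the last step in \cite{OA}, where it rests on different estimates. From that paper we also take the exterior cap used in Section \ref{sec transfer}.

The main results are as follows.
\begin{enumerate}
\item A medium with scalar impedance is determined, up to a diffeomorphism, among {\em all} smooth anisotropic media by its admittance map on any boundary patch. For an arbitrary medium, the same holds for its region of scalar impedance adjacent to the patch (Theorem \ref{main}).
\item For non-magnetic media in $\R^3$ there is no gauge. The data determine the outer boundary of a smooth anisotropic inclusion together with the unknown isotropic background around it (Corollary \ref{R3}).
\end{enumerate}
The theorem of \cite{OA} is used once, to make the permittivities equal. The core of the paper, Theorem \ref{core}, is independent of it. We do not determine the medium inside a birefringent region. Thus the uniqueness problem for two birefringent media is not settled here.

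\section{Maxwell's equations for forms}

In this section we express the data in terms of energies and introduce an elliptic extension of the equations.

Let $M$ be a compact, connected, oriented smooth 3-manifold with non-empty boundary, and let $\Gamma\subset\p M$ be non-empty and open. As in \cite{KLS}, a {\em medium} is a pair of smooth Riemannian metrics $g_\epsilon$, $g_\mu$. We denote their Hodge operators from 1-forms to 2-forms by $\epsilon$ and $\mu$. Maxwell's equations for the 1-forms $E$ and $H$ are
\begin{equation}\label{maxwell}
 \mu H_t=-dE,\qquad \epsilon E_t=dH.
\end{equation}
In oriented coordinates we identify forms with vectors. Then $d$ is the curl, and $\epsilon=\sqrt{\det g_\epsilon}\,g_\epsilon^{-1}$ is an arbitrary positive symmetric matrix. We write $E\cdot B$ for the wedge product of a 1-form and a 2-form. A diffeomorphism acts on a medium by pulling back both metrics.

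The medium has {\em scalar impedance} at $x$ if $\mu(x)=\alpha^2\epsilon(x)$ for a number $\alpha>0$. Consider the interior, relative to $M$, of the set of such points. We denote by $O^\Gamma$ the union of its components that meet $\Gamma$.

Let ${\mathcal H}$ be the space of complex $L^2$ 1-forms with the inner product
\[
 (E,E')=\int_M\epsilon E\cdot\overline{E'} .
\]
We write $\bt$ for the tangential trace, $H(d)=\{E\in{\mathcal H}: dE\in L^2\}$, and $\Hnull(d)$ for the subspace where $\bt E=0$. The codifferential $\delta$ refers to $g_\epsilon$, and $H(\delta)=\{E\in{\mathcal H}:\delta E\in L^2\}$.

\subsection{Admittance map and energy}

Let $f$ be a smooth time-dependent 1-form on $\p M$ with compact support in $\R_+\times\Gamma$. Solve (\ref{maxwell}) with $\bt E=f$ and zero initial data. The {\em admittance map} is
\[
 \Z f=\bt H|_{\R_+\times\Gamma}.
\]
For $\tau>0$ and a time-independent smooth 1-form $f$ compactly supported in $\Gamma$, we set
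\[
 {\mathfrak a}^\tau(E,E')=\int_M\mu^{-1}dE\cdot\overline{dE'}+\tau^2(E,E'),\qquad
 e^\tau(f)=\min_{\bt E=f}{\mathfrak a}^\tau(E,E),
\]
where $E\in H(d)$. The minimizer is smooth up to the boundary, also when a smooth interior source is added. This follows by applying the regularity theory of \cite{Sc} alternately to $E$, with the metric $g_\epsilon$, and to $\mu^{-1}dE$, with the metric $g_\mu$.

\begin{lemma}\label{energy}
The admittance map determines $e^\tau(f)$ for all $\tau>0$ and all $f$.
\end{lemma}

{\em Proof:} Use the source $\beta(t)f$, where $\beta\in C_0^\infty(\R_+)$ is non-negative and not zero. By conservation of energy, $E$ and $H$ stay bounded in $H(d)$. Their Laplace transforms satisfy $d\hat E=-\tau\mu\hat H$ and $d\hat H=\tau\epsilon\hat E$. Hence $\hat E/\hat\beta(\tau)$ is the minimizer, and Stokes' formula gives
\[
 e^\tau(f)=-\frac{\tau}{\hat\beta(\tau)}\int_\Gamma\overline f\wedge\bt\hat H. \eqno\Box
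\]

\smallskip
{\bf Remark 1.} Below we use only the energies $e^\tau$. They are meromorphic in $\tau^2$, so $\Z$ may be replaced by the time-harmonic admittance maps on any interval of frequencies.
\smallskip

The next lemma identifies the static limit; compare \cite{La}.

\begin{lemma}\label{static}
Assume that $H^1(M,\p M;\R)=0$. Let $\varphi\in C_0^\infty(\Gamma)$, and let $u$ be its $g_\epsilon$-harmonic extension. Then $\tau^{-2}e^\tau(d\varphi)\to\|du\|^2$ as $\tau\to0$.
\end{lemma}

{\em Proof:} The competitor $du$ gives $\tau^{-2}e^\tau(d\varphi)\leq\|du\|^2$. Write the minimizer as $du+E_\tau$ with $E_\tau\in\Hnull(d)$. Then $E_\tau$ is bounded in ${\mathcal H}$ and $dE_\tau\to0$. Every weak limit of $E_\tau$ is a closed form in $\Hnull(d)$. By the topological assumption and the Hodge decomposition \cite{Sc}, it belongs to $dH_0^1(M)$, and so it is orthogonal to $du$. Thus $\liminf\|du+E_\tau\|^2\geq\|du\|^2$. \hfill$\Box$

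\subsection{Elliptic extension}\label{sec extension}

Let $L$ be the self-adjoint operator in ${\mathcal H}$ defined by the form $\int\mu^{-1}dE\cdot\overline{dE}$ on $\Hnull(d)$. Its kernel
\[
 \K=\{E\in\Hnull(d):dE=0\}\supset dH_0^1(M)
\]
does not depend on $\mu$. Given a smooth function $\alpha>0$, let $A$ be the self-adjoint operator defined by the form
\begin{equation}\label{form}
 \int_M\big(|dE|_\mu^2+\alpha^{-2}|\delta E|^2\big)\,dV_\epsilon,\qquad E\in\Hnull(d)\cap H(\delta).
\end{equation}
Here $|B|_\mu^2\,dV_\epsilon=\mu^{-1}B\cdot\overline B$. The operator $A$ plays the role of the square of the Dirac type operator of \cite{KLS}. Since $d=0$ on $\K$ and $\delta=0$ on $\K^\perp$, the form splits, and
\begin{equation}\label{split}
 A=G\oplus L|_{\K^\perp}\quad\hbox{in }\ \K\oplus\K^\perp,
\end{equation}
where $G$ does not depend on $\mu$.

In the interior of $M$, $A$ is an elliptic differential operator. Its principal symbol $\sigma$ is given by
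\begin{equation}\label{symbol}
 \langle\sigma(x,\xi)E,E\rangle=|\xi\wedge E|_\mu^2+\alpha^{-2}|\langle\xi,E\rangle|^2,
\end{equation}
with pointwise products taken in $g_\epsilon$. Where $\mu=\alpha^2\epsilon$, we have $\sigma=|\xi|_g^2I$ for the {\em travel time metric} $g=\alpha^2g_\epsilon$.

\begin{lemma}\label{speed}
Let $\vartheta$ be a Lipschitz function with $\sigma(x,d\vartheta)\leq c^2I$ almost everywhere. Let $F$ be a smooth form with compact support in $M^{\rm int}\cap\{\vartheta\leq a\}$. Then $\cos(t\sqrt A)F$ vanishes where $\vartheta>a+c|t|$.
\end{lemma}

{\em Proof:} Write the form (\ref{form}) as $\|QE\|^2$. Put $w=\cos(t\sqrt A)F$ and $W=e^{\lambda(\vartheta-a-ct)}$ with $\lambda>0$. Multiplication by $W$ preserves the form domain, and $|[Q,W]w_t|\leq\lambda cW|w_t|$. Hence
\[
 \frac d{dt}\int W(|w_t|^2+|Qw|^2)
 =-\lambda c\int W(|w_t|^2+|Qw|^2)-2\re\int\langle Qw,[Q,W]w_t\rangle\leq0.
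\]
Letting $\lambda\to\infty$, we get $w_t=0$ where $\vartheta>a+ct$, $t\geq0$. The claim follows because $w$ is even in $t$. \hfill$\Box$

\section{Inverse problem}

We now compare two media $(\epsilon_j,\mu_j)$, $j=1,2$, on $M$. Objects belonging to them carry the index $j$.

\begin{theorem}\label{main}
Assume that $H^1(M,\p M;\R)=0$ and $\Z_1=\Z_2$. Then there is a diffeomorphism $\Phi$ of $M$, equal to the identity on $\Gamma$, such that
\[
 \epsilon_2=\Phi^*\epsilon_1\ \hbox{ on }M,\qquad \Phi(O_2^\Gamma)=O_1^\Gamma,\qquad
 \mu_2=\Phi^*\mu_1\ \hbox{ on }O_2^\Gamma.
\]
In particular, if the first medium has scalar impedance everywhere, then $(\epsilon_2,\mu_2)=\Phi^*(\epsilon_1,\mu_1)$ on $M$.
\end{theorem}

Most of the section is devoted to the following statement, which needs no topological assumption.

\begin{theorem}\label{core}
Assume that $\epsilon_1=\epsilon_2$ and $\Z_1=\Z_2$. Then $O_1^\Gamma=O_2^\Gamma$, and $\mu_1=\mu_2$ on this set.
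\end{theorem}

\subsection{Reduction to a common permittivity}

We quote Theorem 1.1 and Corollary 1.2 of \cite{OA}.

\begin{theorem}\label{calderon}
Let $g_1,g_2$ be smooth Riemannian metrics on a compact connected manifold $M$ with boundary, of dimension at least three. Let $\Gamma\subset\p M$ be non-empty and open. Assume that for every $\varphi\in C_0^\infty(\Gamma)$ the $g_1$- and $g_2$-harmonic extensions of $\varphi$ have the same Dirichlet energy. Then $g_2=\Phi^*g_1$ for a diffeomorphism $\Phi$ of $M$ that is the identity on $\Gamma$.
\end{theorem}

{\em Proof of Theorem \ref{main}, assuming Theorem \ref{core}:} By Lemmas \ref{energy} and \ref{static}, Theorem \ref{calderon} applies to $g_{\epsilon_1}$ and $g_{\epsilon_2}$. The resulting map $\Phi$ fixes $\Gamma$, so it preserves the orientation. Therefore $\Phi^*(\epsilon_1,\mu_1)$ has the admittance map $\Z_1$. Apply Theorem \ref{core} to this medium and to $(\epsilon_2,\mu_2)$. \hfill$\Box$
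\smallskip

From now on $\epsilon_1=\epsilon_2=\epsilon$ and $e_1^\tau=e_2^\tau$. It suffices to prove that $\mu_1=\mu_2$ on $O_1^\Gamma$. Indeed, this implies $O_1^\Gamma\subset O_2^\Gamma$, and the two media can be interchanged. We fix a component of $O_1^\Gamma$ and replace $\Gamma$ by its intersection with this component.

\begin{lemma}\label{jets}
The tensor $\mu_1-\mu_2$ vanishes to infinite order on $\Gamma$.
\end{lemma}

The proof is given in the Appendix.

\subsection{The transfer operator}\label{sec transfer}

Push the boundary outwards by a small smooth bump whose support is compact in $\Gamma$ and whose positivity set is connected. This gives a smooth compact manifold $N\supset M$. Let $U=N^{\rm int}\setminus M$ be the added cap. Extend the first medium smoothly to $N$, keeping the impedance scalar, and put $\mu_2=\mu_1$ in $U$. By Lemma \ref{jets}, the second medium is also smooth on $N$.

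Let $O\subset N^{\rm int}$ be the interior of the union of $U$ and the chosen component. This set is connected. Choose a smooth function $\alpha>0$ on $N$ with $\mu_1=\alpha^2\epsilon$ in $O$, for instance $\alpha^6=\det\mu_1/\det\epsilon$. We use the notation of Section \ref{sec extension} on $N$, with this $\alpha$ for both media. Distances $d(\cdot,\cdot)$ and balls refer to $g=\alpha^2g_\epsilon$.

\begin{lemma}\label{transfer}
There is a partial isometry $\U$ of ${\mathcal H}$, commuting with complex conjugation, with the following properties.
\begin{enumerate}
\item[i.] $\U h(A_1)=h(A_2)\U$ for bounded Borel functions $h$, and the initial space of $\U$ is invariant under $h(A_1)$.
\item[ii.] $\U F=F$ if $F\in\K$ or $F\in L^2(U)$.
\end{enumerate}
\end{lemma}

{\em Proof:} Let $F$ be smooth and compactly supported in $U$. On $\Hnull(d)$ consider
\[
 J_j(E)={\mathfrak a}_j^\tau(E,E)-2\re(F,E),
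\]
with integrals over $N$. Its minimum is $-((L_j+\tau^2)^{-1}F,F)$. Let $E$ minimize $J_1$. The tangential trace $f$ of $E$ on $\p M$ is smooth and compactly supported in $\Gamma$, and $E|_M$ realizes $e_1^\tau(f)$. Replace $E|_M$ by the form that realizes $e_2^\tau(f)$. The new form lies in $\Hnull(d)$, and $J_2$ takes on it the value $\min J_1$. Thus $\min J_2\leq\min J_1$, and by symmetry the minima are equal.

This holds for all $\tau>0$, so the spectral measures of $F$ for $L_1$ and $L_2$ coincide. By polarization,
\[
 (h(L_1)F,h'(L_1)F')=(h(L_2)F,h'(L_2)F'),\qquad F,F'\in L^2(U).
\]
This is the spectral form of the Blagovestchenskii identity. It shows that $h(L_1)F\mapsto h(L_2)F$ extends to an isometry $\U_0$ on the closed span ${\mathcal C}$ of the forms $h(L_1)F$. The isometry $\U_0$ intertwines $L_1$ and $L_2$. As $\K$ is the kernel of both operators, $\U_0$ maps ${\mathcal C}\cap\K^\perp$ into $\K^\perp$ and is the identity on ${\mathcal C}\cap\K$.

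Define $\U$ as the identity on $\K$, as $\U_0$ on ${\mathcal C}\cap\K^\perp$, and as zero on the orthogonal complement of these two spaces. It extends $\U_0$, which gives ii. Property i follows from (\ref{split}). All the operators involved are real. \hfill$\Box$
\smallskip

Put $R=\U-I$. Let $V\subset N^{\rm int}$ be the largest open set such that $R=0$ on $L^2(V)$. It exists by a partition of unity, and $V\supset U$. A vector fixed by a contraction is also fixed by its adjoint. Hence
\begin{equation}\label{R zero}
 R\,du=R^*du=0\quad(u\in H_0^1(N)),\qquad R\psi|_V=0\quad(\psi\in{\mathcal H}).
\end{equation}
For $F\in C_0^\infty(V)$ we have $A_2F=A_2\U F=\U A_1F=A_1F$. Every real 2-form in three dimensions is of the form $\xi\wedge E$, so (\ref{symbol}) gives $\mu_1=\mu_2$ in $V$. Theorem \ref{core} is thus reduced to the inclusion $O\subset V$.

Finally, $A_2^m\U\psi=\U A_1^m\psi$ for test forms $\psi$. Interior elliptic estimates give, for every relatively compact open $Y\subset N^{\rm int}$,
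\begin{equation}\label{sobolev}
 \|R\psi\|_{H^{2m}(Y)}\leq C_m\|\psi\|_{H^{2m}},\qquad\psi\in C_0^\infty(Y),\quad m=0,1,\dots
\end{equation}

\subsection{Local controllability}

We need Tataru's unique continuation theorem \cite{Ta}, in the version for principally scalar systems \cite{EINT}; see also \cite{KOP}.

\begin{theorem}\label{ucp}
Let $A$ be a second order system with smooth time-independent coefficients and principal symbol $|\xi|_g^2I$ near a closed ball $\overline B(z,a)$. Assume that $w\in C(\R,L^2)$ solves $w_{tt}+Aw=0$ in $]-a,a[\,\times B(z,a)$ and vanishes in $]-a,a[\,\times B(z,\kappa)$ for some $\kappa>0$. Then $w=0$ where $|t|+d(x,z)<a$.
\end{theorem}

The statement for weak solutions follows from that for smooth ones by mollification in time.

We measure the discrepancy between the media by the smallest function $\rho\geq0$ such that
\[
 \big||B|_{\mu_2}^2-|B|_{\mu_1}^2\big|\leq\rho(x)|B|_{\mu_1}^2
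\]
for all 2-forms $B$ at $x$. It is comparable to $|\mu_2^{-1}-\mu_1^{-1}|$.

\begin{lemma}\label{control}
Let $z\in V$, $b<1$, $\overline B(z,b)\subset O$, and $\rho\leq r$ in $B(z,b)$. Assume that $\psi\in{\mathcal H}$ is supported in $\overline B(z,a)$ and that $a+r<b$. Then $\|\U\psi\|=\|\psi\|$, and $\U\psi$ is supported in $\overline B(z,a+r)$.
\end{lemma}

{\em Proof:} Take $\kappa>0$ so small that $B(z,\kappa)\subset V$ and $a+r+\kappa<b$. Let $X_j$ be the closed span of the waves
\[
 \cos(t\sqrt{A_j})F,\qquad |t|<a,\quad F\in C_0^\infty(B(z,\kappa)).
\]
By Lemma \ref{transfer} and the definition of $V$, the operator $\U$ maps $X_1$ isometrically into $X_2$.

If $\psi'\perp X_1$, then $\cos(t\sqrt{A_1})\psi'$ vanishes in $]-a,a[\,\times B(z,\kappa)$. By Theorem \ref{ucp}, $\psi'=0$ in $B(z,a)$. Hence $\psi\in(X_1^\perp)^\perp=X_1$.

On the other hand, $\sigma_2\leq(1+r)^2|\xi|_g^2I$ in $B(z,b)$. Lemma \ref{speed}, with $\vartheta=\min(d(\cdot,z),b)$, shows that the elements of $X_2$ are supported in $\overline B(z,a+r+\kappa)$. Now let $\kappa\to0$. \hfill$\Box$

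\subsection{Functions with positive real part}\label{sec positive}

Suppose, for contradiction, that $O\not\subset V$. Since $O$ is connected, there is a ball $B(z',2a_0)\subset V$ with a point $y_0\notin V$ on its boundary. We may take $5a_0<1$ so small that $B(z',5a_0)$ is a convex normal ball with closure in $O$. Let $z_0$ be the midpoint of the radius from $z'$ to $y_0$. Then $\overline B(z_0,a_0)\setminus\{y_0\}\subset V$. Put
\[
 B_s=B(z_0,a_0+s),\qquad r(s)=\sup_{B_s}\rho .
\]
The set $\overline B_s\setminus V$ shrinks to $y_0$ as $s\to0$. Since $\mu_1-\mu_2$ is smooth and vanishes in $B_0$,
\begin{equation}\label{flat}
 r(s)=O(s^m)\quad\hbox{for every }m.
\end{equation}

Let $v_1,v_2\in T_{z_0}N$ be orthonormal and orthogonal to the direction of $y_0$. For small $\ell>0$ set
\[
 z_1=\exp_{z_0}(\ell v_1),\quad z_2=\exp_{z_0}(\ell v_2),\quad z_3=z_0,\qquad x^k=d(\cdot,z_k).
\]
As $\ell\to0$, the functions $(x^3-x^1)/\ell$, $(x^3-x^2)/\ell$, $x^3$ converge in $C^\infty$ near $y_0$ to a system of polar coordinates about $z_0$. Hence there are a fixed coordinate neighbourhood $Y$ of $y_0$ and $\ell_0\in\,]0,a_0[$ such that $x=(x^1,x^2,x^3)$ is a chart on $Y$ for $\ell\leq\ell_0$. The derivatives of $x$ are uniformly bounded there, and those of its inverse are bounded by powers of $1/\ell$. Decreasing $\ell_0$, we choose $s_0<a_0$ so that
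\[
 \overline B_{s_0}\setminus V\subset\{y\in Y:d(y,\p Y)>8\ell_0\}.
\]

In this section and the next one we assume that
\begin{equation}\label{range}
 8\ell<s\leq s_0,\qquad r:=r(s)\leq\ell\leq\ell_0,
\end{equation}
and we write
\[
 Y_k=\{y\in Y\cap B_{s-k\ell}:d(y,\p Y)>k\ell\},\qquad k\leq8.
\]
Then $B_{s-k\ell}\setminus V\subset Y_k$. There are cut-off functions in $C_0^\infty(Y_k)$, equal to one on $Y_{k+1}$, with derivatives bounded by powers of $1/\ell$.

The Sobolev norms $\|\cdot\|_n$ are taken in a fixed chart on $Y$. The letters $C$ and $n$ denote constants that may increase from line to line but never depend on $s$ or $\ell$. For an operator $T$ we write {\em $T\prec\eta$ on $Y_k$} if
\[
 |(T\psi,\psi')|\leq C\ell^{-n}\eta\,\|\psi\|_n\|\psi'\|_n,\qquad\psi,\psi'\in C_0^\infty(Y_k).
\]
By complex polarization, it is enough to check this for $\psi'=\psi$. The relation is preserved when $T$ is multiplied on either side by a function with uniformly bounded derivatives.

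For $\psi\in C_0^\infty(Y_3)$ and $\zeta\in\C^3$ we define the entire functions
\begin{eqnarray*}
 p_\psi(\zeta)&=&(e^{-i\zeta\cdot x}Re^{i\zeta\cdot x}\psi,\psi),\\
 q_\psi(\zeta)&=&\|\psi\|^2-e^{ir(\zeta_1+\zeta_2+\zeta_3)}\big(\|\psi\|^2+p_\psi(\zeta)\big).
\end{eqnarray*}

\begin{lemma}\label{positive}
If $\im\zeta_k\geq0$ for $k=1,2,3$, then $\big|\,\|\psi\|^2-q_\psi(\zeta)\big|\leq\|\psi\|^2$. In particular, $q_\psi$ is bounded there and $\re q_\psi\geq0$.
\end{lemma}

{\em Proof:} Let $\psi\in{\mathcal H}$ have compact support in $Y_3$. On this support $x^k<a_0+s-2\ell$, and $B(z_k,a_0+s-\ell)\subset B_s$. So Lemma \ref{control} applies with each of the centres $z_k$. If $x^k\leq a$ on the support of $\psi$, then $x^k\leq a+r$ on the support of $\U\psi$.

Let $\nu=\im\zeta$, $\varphi=\nu\cdot x$ and $r'=r(\nu_1+\nu_2+\nu_3)$. Decompose $\psi$ into pieces supported in small cubes of the chart $x$, and let the size of the cubes tend to zero. We find that $\U(1_{\{\varphi\leq a\}}\psi)$ is supported in $\{\varphi\leq a+r'\}$. Consequently,
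\[
 \|1_{\{\varphi>a+r'\}}\U\psi\|^2\leq\|1_{\{\varphi>a\}}\psi\|^2,\qquad a\in\R.
\]
Multiplying by $2e^{2a}$ and integrating in $a$ gives $\|e^\varphi\U\psi\|\leq e^{r'}\|e^\varphi\psi\|$. Apply this to $e^{i\zeta\cdot x}\psi$. \hfill$\Box$
\smallskip

Let $q$ be holomorphic in the upper half-plane with $\re q\geq0$. The Schwarz--Pick lemma says that
\begin{equation}\label{pick}
 |q'(\lambda)|\leq\re q(\lambda)/\im\lambda.
\end{equation}
In particular, $|q'|\leq|q|/\im\lambda$. Integrating along vertical and horizontal segments, we obtain
\begin{equation}\label{harnack}
 |q(i)|\leq t^{-1}|q(it)|\quad(0<t<1),\qquad
 |q(\xi+i)|\leq C\langle\xi\rangle^2|q(i)|\quad(\xi\in\R),
\end{equation}
where $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

We use the commutators $R_k=[R,x^k]$ and $R_{jk}=[R_j,x^k]=R_{kj}$. By (\ref{R zero}), $R\,du=R\,d(x^ku)=0$ for $u\in C_0^\infty(Y)$. Therefore
\begin{equation}\label{id1}
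 R(u\,dx^k)=-R_k\,du.
\end{equation}
Apply this to $x^ju$, and subtract (\ref{id1}) multiplied by $x^j$. The result is
\begin{equation}\label{id2}
 R_j(u\,dx^k)+R_k(u\,dx^j)=-R_{jk}\,du.
\end{equation}

\begin{lemma}\label{linear}
We have $R_k\prec r$ and $R\prec r$ on $Y_4$. Moreover,
\begin{equation}\label{L2}
 \|R\psi\|\leq C\ell^{-n}r^{2/3}\|\psi\|_n,\qquad\psi\in C_0^\infty(Y_6).
\end{equation}
\end{lemma}

{\em Proof:} Put $\bi=(i,i,i)$ and $\D(\psi)=\re q_\psi(\bi)$. By Lemma \ref{positive}, $\D$ is a non-negative Hermitian form. Hence $\D^{1/2}$ is a seminorm, and it is continuous in ${\mathcal H}$.

First let $\psi=du$ with $u\in C_0^\infty(Y_3)$. By (\ref{R zero}),
\[
 p_{du}(\zeta)=\big(R(e^{i\zeta\cdot x}-1)du,\,(e^{i\overline\zeta\cdot x}-1)du\big)=O(|\zeta|^2)
\]
as $\zeta\to0$. Thus $q_{du}(t\bi)=3rt\|du\|^2+O(t^2)$. The first inequality in (\ref{harnack}), with $t\to0$, gives $|q_{du}(\bi)|\leq3r\|du\|^2$. The second one, applied in each variable in turn, gives
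\[
 |q_{du}(\xi+\bi)|\leq Cr\langle\xi\rangle^6\|du\|^2,\qquad\xi\in\R^3.
\]
Since $p_{e^{i\xi\cdot x}\psi}(\zeta)=p_\psi(\xi+\zeta)$, it follows that
\[
 \D(e^{i\xi\cdot x}du)\leq3r|\xi|\,\|du\|^2+|q_{du}(\xi+\bi)|\leq Cr\langle\xi\rangle^6\|du\|^2.
\]

Now let $\psi=\sum\psi_k\,dx^k\in C_0^\infty(Y_4)$. Take $\chi\in C_0^\infty(Y_3)$ equal to one on $Y_4$, so that $\psi=\sum\psi_k\,d(\chi x^k)$. Write $\psi_k$ as a Fourier integral in the chart $x$, and use the triangle inequality for $\D^{1/2}$. This gives
\[
 \D(\psi)\leq C\ell^{-n}r\|\psi\|_n^2.
\]
By (\ref{pick}), $|\p_kq_\psi(\bi)|\leq\D(\psi)$. Hence $|\p_kp_\psi(\bi)|\leq e^{3r}(\D(\psi)+r\|\psi\|^2)$. With $\varphi=x^1+x^2+x^3$ we have
\[
 \p_kp_\psi(\bi)=i(e^\varphi R_ke^{-\varphi}\psi,\psi).
\]
Therefore $R_k\prec r$ on $Y_4$. By (\ref{id1}), $R\psi=-\sum R_k\,d\psi_k$, so also $R\prec r$ on $Y_4$.

Finally, let $\psi\in C_0^\infty(Y_6)$. By Lemma \ref{control} and (\ref{R zero}), the form $R\psi$ is supported in $B_{s-5\ell}\setminus V\subset Y_5$. Inserting a cut-off function in the estimate just proved, we get $\|R\psi\|_{-m}\leq C\ell^{-n}r\|\psi\|_m$ for some fixed $m$. Now (\ref{L2}) follows from (\ref{sobolev}) and the inequality
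\[
 \|R\psi\|\leq C\|R\psi\|_{-m}^{2/3}\|R\psi\|_{2m}^{1/3}. \eqno\Box
\]

\subsection{Superlinear estimates}

The exponent $2/3$ in (\ref{L2}) is useful because it exceeds $1/2$. It implies that the boundary values of $\re q_\psi$ are much smaller than $r$ on a long interval. As a consequence, $q_\psi$ is almost affine. In this section we assume $r>0$.

\begin{lemma}\label{second}
There is $\theta\in\,]0,1/3[$, independent of $s$ and $\ell$, such that $R_{jk}\prec r^{1+\theta}$ on $Y_6$.
\end{lemma}

{\em Proof:} Let $\psi\in C_0^\infty(Y_6)$, and let $\nu$ be the sum of two standard basis vectors of $\R^3$, possibly equal. Put
\[
 \varphi=\nu\cdot x,\qquad p(\lambda)=p_\psi(\lambda\nu),\qquad q(\lambda)=q_\psi(\lambda\nu).
\]
For real $t$ let $\psi_t=e^{it\varphi}\psi$. By Lemma \ref{control}, $\|\U\psi_t\|=\|\psi_t\|$. Hence, by (\ref{L2}),
\[
 \re q(t)=\tfrac12\|e^{2irt}\U\psi_t-\psi_t\|^2\leq\|R\psi_t\|^2+4r^2t^2\|\psi\|^2
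 \leq C\ell^{-n}r^{4/3}\langle t\rangle^{m}\|\psi\|_n^2
\]
for some fixed $m$. Lemma \ref{linear} also gives
\begin{equation}\label{at i}
 |p(i)|+|p'(i)|+|q(i)|\leq C\ell^{-n}r\|\psi\|_n^2.
\end{equation}

As $q$ is bounded in the upper half-plane, the Poisson and Schwarz formulas yield
\[
 \re q(i)=\frac1\pi\int\frac{\re q(t)}{1+t^2}\,dt,\qquad
 q''(i)=\frac2{\pi i}\int\frac{\re q(t)}{(t-i)^3}\,dt.
\]
Split the last integral at $|t|=\Lambda\geq1$. Since $\re q\geq0$, the part with $|t|>\Lambda$ contributes at most $2\re q(i)/\Lambda$. Thus
\[
 |q''(i)|\leq C\ell^{-n}\big(r^{4/3}\Lambda^{m+1}+r\Lambda^{-1}\big)\|\psi\|_n^2.
\]
With $\theta=1/(3m+6)$ and $\Lambda=r^{-\theta}$, both terms in the brackets equal $r^{1+\theta}$. Furthermore,
\[
 -e^{2r}q''(i)=p''(i)+4irp'(i)-4r^2(\|\psi\|^2+p(i)).
\]
By (\ref{at i}), $p''(i)$ therefore satisfies the same bound as $q''(i)$. Since
\[
 p''(i)=-\sum_{j,k}\nu_j\nu_k(e^\varphi R_{jk}e^{-\varphi}\psi,\psi),
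\]
the claim follows by varying $\nu$. \hfill$\Box$
\smallskip

Thus $R$ is close to a first order differential operator. It is also almost skew-symmetric, and it annihilates gradients. These properties force it to be small.

\begin{lemma}\label{small}
We have $R\prec r^{1+\theta}$ on $Y_7$.
\end{lemma}

{\em Proof:} For real $u,u'\in C_0^\infty(Y_7)$ consider the real numbers
\[
 \beta_{jkl}(u,u')=\big(R_j(u\,dx^k),u'dx^l\big).
\]
We write $\approx$ for equality up to an error bounded by $C\ell^{-n}r^{1+\theta}\|u\|_n\|u'\|_n$. By (\ref{id2}) and Lemma \ref{second},
\begin{equation}\label{anti}
 \beta_{jkl}(u,u')\approx-\beta_{kjl}(u,u').
\end{equation}

Since $\U$ is isometric on forms supported in $Y_6$, for such forms
\[
 (R\psi,\psi')+(\psi,R\psi')=-(R\psi,R\psi').
\]
By (\ref{L2}), $R+R^*\prec r^{4/3}$ on $Y_6$. Commuting with $x^j$ gives $R_j-R_j^*\prec r^{4/3}$, so that
\begin{equation}\label{sym1}
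 \beta_{jkl}(u,u')\approx\beta_{jlk}(u',u).
\end{equation}

Next we use the identity
\[
 [R_j,e^{i\xi\cdot x}]=i\sum_k\xi_k\int_0^1e^{i(1-t)\xi\cdot x}R_{jk}\,e^{it\xi\cdot x}\,dt.
\]
Together with Lemma \ref{second} and the Fourier inversion formula for $u$, it gives $[R_j,u]\prec r^{1+\theta}\|u\|_n$ on $Y_6$. Take a real $\chi\in C_0^\infty(Y_6)$ equal to one on $Y_7$. Then
\[
 \beta_{jkl}(u,u')=\big(R_j(u\chi\,dx^k),u'dx^l\big)\approx\big(R_j(\chi\,dx^k),uu'dx^l\big),
\]
and the right side is symmetric in $u$ and $u'$. Hence (\ref{sym1}) implies
\begin{equation}\label{sym2}
 \beta_{jkl}(u,u')\approx\beta_{jlk}(u,u').
\end{equation}

Applying (\ref{anti}) and (\ref{sym2}) alternately, as in the uniqueness proof for the Levi-Civita connection, we obtain
\[
 \beta_{jkl}\approx-\beta_{kjl}\approx-\beta_{klj}\approx\beta_{lkj}\approx\beta_{ljk}
 \approx-\beta_{jlk}\approx-\beta_{jkl}.
\]
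So $\beta_{jkl}\approx0$, that is, $R_j\prec r^{1+\theta}$ on $Y_7$. The claim follows from (\ref{id1}). \hfill$\Box$

\subsection{Determination of the permeability}

\begin{proposition}\label{step}
There are $C$, $n$ and $\gamma>0$ such that
\[
 r(s-8\ell)\leq C\ell^{-n}r(s)^{1+\gamma}
\]
whenever $8\ell<s\leq s_0$ and $0<\ell\leq\ell_0$.
\end{proposition}

{\em Proof:} Put $\gamma=\theta/2$. The function $r(s)$ is non-decreasing, so the estimate is trivial if $r(s)=0$ or $r(s)>\ell$. We may thus assume (\ref{range}) with $r>0$.

The relation $A_2\U\psi=\U A_1\psi$ gives, for test forms,
\[
 ((A_2-A_1)\psi,\psi')=(RA_1\psi,\psi')-(R\psi,A_2\psi').
\]
By Lemma \ref{small}, $A_2-A_1\prec r^{1+\theta}$ on $Y_7$. The same bound holds for the double commutators of $A_2-A_1$ with the functions of the fixed chart. These commutators are multiplication operators by the coefficients of $\sigma_2-\sigma_1$. By (\ref{symbol}), the entries of $K=\mu_2^{-1}-\mu_1^{-1}$ are linear combinations of those coefficients, with fixed smooth weights.

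Let $\chi\in C_0^\infty(Y_7)$ be equal to one on $Y_8$. Test the bound with $\chi$ in one argument and an arbitrary multiple of $\chi$ in the other. We obtain, for some fixed $m$,
\[
 \|\chi^2K\|_{-m}\leq C\ell^{-n}r^{1+\theta}.
\]
As $K$ is smooth, $\|\chi^2K\|_{m'}\leq C_{m'}\ell^{-m'}$ for every $m'$. Interpolation with a sufficiently large fixed $m'$ gives $\|\chi^2K\|_2\leq C\ell^{-n}r^{1+\gamma}$. By the Sobolev embedding, $\rho\leq C\ell^{-n}r^{1+\gamma}$ on $Y_8$. Finally, $B_{s-8\ell}\subset Y_8\cup V$ and $\rho=0$ in $V$. \hfill$\Box$
\smallskip

{\em Proof of Theorem \ref{core}:} Fix the constants of Proposition \ref{step}. For small $s>0$ put
\[
 r_k=r\big((1+2^{-k})s/2\big),\qquad k=0,1,\dots
\]
The proposition, with $\ell=2^{-k-5}s$, gives
\[
 r_{k+1}\leq C(32/s)^n\,2^{nk}\,r_k^{1+\gamma}.
\]
By (\ref{flat}) we can choose $s$ so small that $C(32/s)^nr_0^\gamma\leq2^{-n/\gamma}$. Induction then shows that $r_k\leq2^{-nk/\gamma}r_0$ for all $k$. Hence $r(s/2)=0$.

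Now apply (\ref{L2}) with $s/2$ in place of $s$, with $r=0$, and with a small $\ell$. It shows that $R$ vanishes on test forms supported near $y_0$. Thus $y_0\in V$, contrary to the choice of $y_0$. Therefore $O\subset V$, and $\mu_1=\mu_2$ in $O$. By continuity, the equality holds on the whole chosen component of $O_1^\Gamma$. \hfill$\Box$

\subsection{Media in $\R^3$}

Let $M$ be the closure of a bounded smooth domain in $\R^3$ with connected boundary, of any genus. By Lefschetz and Alexander duality, $H^1(M,\p M;\R)=0$. We regard $\epsilon_j$ and $\mu_j$ as smooth positive symmetric matrices.

\begin{corollary}\label{R3}
Assume that $\Z_1=\Z_2$ on a non-empty open set $\Gamma\subset\p M$.
\begin{enumerate}
\item[i.] If the first medium is isotropic, or more generally has scalar impedance, then there is a diffeomorphism $\Phi$ of $M$ fixing $\Gamma$ such that
\[
 \epsilon_2=\det(D\Phi)\,(D\Phi)^{-1}(\epsilon_1\circ\Phi)(D\Phi)^{-T},
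\]
and the same formula relates $\mu_2$ to $\mu_1$. In particular, the second medium is nowhere birefringent.
\item[ii.] If $\mu_1=\mu_2=I$ and $\epsilon_1,\epsilon_2$ are arbitrary, then $O_1^\Gamma=O_2^\Gamma$, and $\epsilon_1=\epsilon_2$ on this set. In particular, if $\epsilon_1$ is scalar, then $\epsilon_2=\epsilon_1$ in $M$.
\end{enumerate}
\end{corollary}

{\em Proof:} Part i is Theorem \ref{main} written in Euclidean coordinates. In part ii, the map $\Phi$ of that theorem preserves the Euclidean metric on $O_2^\Gamma$. On each component it is therefore a rigid motion. This motion fixes an open piece of $\Gamma$ and preserves the inward normal, so it is the identity. \hfill$\Box$
\smallskip

{\bf Remark 2.} When $\Gamma=\p M$, part ii does not require Theorem \ref{calderon}, and $\p M$ need not be connected. Indeed, the substitution $(E,H)\mapsto(H,-E)$ interchanges $\epsilon$ and $\mu$. So the data determine the energies $e^\tau$ of the interchanged media, and the proof of Theorem \ref{core} applies to them directly.

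\subsection{Outlook}

1. Scalar impedance of the first medium was used in Lemmas \ref{jets} and \ref{control}. If both media are birefringent, the displacement of supports in Lemma \ref{control} can no longer be estimated by their difference alone. This is where our argument stops.

2. The condition $H^1(M,\p M;\R)=0$ enters only through Lemma \ref{static}. Without it, the static limit differs from the Dirichlet energy by a form of finite rank. A version of Theorem \ref{calderon} allowing this term would remove the condition.

3. We have used the admittance map for all positive times. The shortest observation time that suffices for Theorem \ref{main} is not determined here.

\section*{Appendix: Boundary determination}

Here we prove Lemma \ref{jets}. We use monotonicity inequalities of the kind found in \cite{KSS}, \cite{Ik}, together with oscillating boundary data as in \cite{KV}, \cite{Br}. Only solutions for the first medium are constructed.

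Let $E$ realize $e_1^\tau(f)$, and put $H=\mu_1^{-1}dE$. Since $E$ is a competitor for $e_2^\tau(f)=e_1^\tau(f)$,
\begin{equation}\label{mono1}
 \int_MK\,dE\cdot\overline{dE}\geq0,\qquad K=\mu_2^{-1}-\mu_1^{-1}.
\end{equation}
Let $E'$ realize $e_2^\tau(f)$, and let $v\in H_0^1(M)$. As $E'-E\in\Hnull(d)$ and $\int dv\cdot\overline{dE'}=0$,
\[
 e_1^\tau(f)={\mathfrak a}_1^\tau(E,E')=\int_M(H+dv)\cdot\overline{dE'}+\tau^2(E,E').
\]
The Cauchy--Schwarz inequality and the equality of the energies now give
\begin{equation}\label{mono2}
 \int_M\mu_2(H+dv)\cdot\overline{(H+dv)}\geq\int_M\mu_1H\cdot\overline H.
\end{equation}
For $v=0$ this is (\ref{mono1}) with $K$ replaced by $K'=\mu_1^{-1}\mu_2\mu_1^{-1}-\mu_1^{-1}$.

Fix a point of $\Gamma$. Choose coordinates $x=(x',x_3)$ centred there, with $M=\{x_3\geq0\}$ locally and $\epsilon(0)=I$. Multiplying both permeabilities by one constant and rescaling $\tau$, we may assume that $\mu_1(0)=I$. For $\xi\in\R^2$ put $\kappa=\langle\xi\rangle$ and $\zeta=(\xi,i\kappa)$, so that $\zeta\cdot\zeta=-1$. Every vector
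\begin{equation}\label{b}
 b=(b',b_3),\qquad b'\in\C^2,\quad b_3=i\,\xi\cdot b'/\kappa,
\end{equation}
satisfies $b\cdot\zeta=0$, and so has the form $b=i\zeta\times a$ with $a\cdot\zeta=0$. Take a real $\chi\in C_0^\infty(\R^3)$ with $\chi(0)=1$, and set
\[
 \tau=1/h,\qquad\chi_h(x)=\chi(x/\sqrt h),\qquad E^0=h\,a\,e^{i\zeta\cdot x/h}\chi_h,\qquad f=\bt E^0.
\]
On the support of $\chi_h$, the coefficients differ from $I$ by $O(\sqrt h)$, and
\[
 dE^0=b\,e^{i\zeta\cdot x/h}\chi_h+O(\sqrt h\,e^{-\kappa x_3/h}).
\]
The curl of $be^{i\zeta\cdot x/h}$ is $-h^{-1}ae^{i\zeta\cdot x/h}$. An integration by parts therefore gives, for $\psi\in\Hnull(d)$,
\begin{equation}\label{residual}
 |{\mathfrak a}_1^\tau(E^0,\psi)|\leq C\sqrt h\int_{{\rm supp}\,\chi_h}e^{-\kappa x_3/h}\big(|d\psi|+h^{-1}|\psi|\big).
\end{equation}

Let $S_h\subset\Gamma$ be a disc of radius $C\sqrt h$ containing the projection of ${\rm supp}\,\chi_h$. Put $w=c\,{\rm dist}(\cdot,S_h)/h$ with a small constant $c>0$, and $u=E-E^0\in\Hnull(d)$. For small $c$,
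\[
 \re{\mathfrak a}_1^\tau(u,e^{2w}u)\geq C^{-1}\int_Me^{2w}\big(|du|^2+h^{-2}|u|^2\big).
\]
The left side equals $-\re{\mathfrak a}_1^\tau(E^0,e^{2w}u)$. Using (\ref{residual}) and the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{remainder}
 \int_Me^{2w}\,\big|dE-b\,e^{i\zeta\cdot x/h}\chi_h\big|^2\leq Ch^3.
\end{equation}

We argue by induction on $k\geq0$, at all points of $\Gamma$ simultaneously. Assume that $K=x_3^kK_k$ near $0$ with $K_k$ smooth; for $k=0$ this is no condition. We must show that $K_k(0)=0$. We have $|K|\leq Ch^ke^w$ on $M$, so (\ref{remainder}) gives
\[
 \int_MK\,dE\cdot\overline{dE}=h^{k+2}\big(c_k\,K_k(0)b\cdot\overline b+o(1)\big),\qquad c_k>0.
\]
The same holds for $K'=x_3^kK'_k$. By (\ref{mono1}) and (\ref{mono2}), for all vectors (\ref{b}),
\begin{equation}\label{signs}
 K_k(0)b\cdot\overline b\geq0,\qquad K_k'(0)b\cdot\overline b\geq0.
\end{equation}
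Write the real symmetric matrix $K_k(0)$ in tangential and normal blocks,
\[
 K_k(0)=\left(\begin{array}{cc}T&\omega\\ \omega^T&m\end{array}\right).
\]

First we show that $T=0$. Taking $\xi=0$ in (\ref{signs}) gives $T\geq0$. If $k\geq1$, then $K'=-K+O(|K|^2)$, so $K_k'(0)=-K_k(0)$ and $T\leq0$. If $k=0$, we use (\ref{mono2}) with $\xi=0$ and
\[
 v=h\lambda(1-e^{-x_3/h})\chi_h,\qquad\lambda\in\C.
\]
Then $H+dv=(b',\lambda)e^{-x_3/h}\chi_h+o(h)$ in $L^2$. Hence
\[
 \mu_2(0)(b',\lambda)\cdot\overline{(b',\lambda)}\geq|b'|^2.
\]
The minimum of the left side over $\lambda$ is $(I+T)^{-1}b'\cdot\overline{b'}$. So again $T\leq0$.

With $T=0$, the first inequality in (\ref{signs}) reads
\[
 2\re(\omega\cdot b'\,\overline{b_3})+m|b_3|^2\geq0.
\]
Let $\omega^\perp$ be the rotation of $\omega$ by a right angle, and take $b'=\omega+i\omega^\perp$, $\xi=t\omega^\perp$. The left side is $-2t|\omega|^4+O(t^2)$, so $\omega=0$. Choosing $b$ with $b_3\neq0$, we then get $m\geq0$. The second inequality in (\ref{signs}) gives $-m\geq0$ if $k\geq1$, and $(1+m)^{-1}-1\geq0$ if $k=0$. Thus $m=0$, and the induction is complete. \hfill$\Box$

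\end{document}
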